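# The sharp signature inequality for surface bundles over surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every surface bundle X over a surface, with fibre genus at least 2 and base genus at least 1, satisfies |σ(X)| ≤ (5/18)χ(X), and that the constant 5/18 is optimal. For large fibre genus we realise asymptotically all signatures allowed by this bound, over every base. This solves problems of Mess and Endo asymptotically in the fibre genus. It also follows that Kodaira fibrations have Chern slope at most 17/6, and that Vojta's canonical class inequality improves by a factor 5/6, which is optimal in every genus.

## 1. Introduction

All manifolds and bundles are oriented. Let X be a Σ_g-bundle over Σ_h with g ≥ 2 and h ≥ 1. Then χ(X) = 4(g−1)(h−1), and the signature σ(X) is divisible by 4 [Me].

For g ≥ 3, let h_g(n) be the least base genus of a Σ_g-bundle of signature 4n, and let H_g = lim h_g(n)/n. Endo asked for h_g(n), and Mess asked for H_g [Ki, Problem 2.18]. Monden's paper [Mon], our starting point, gives the history.

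**Previous results.**

- Kotschick [Ko1] proved 2|σ| ≤ χ by Seiberg–Witten theory. He conjectured the Bogomolov–Miyaoka–Yau bound 3|σ| ≤ χ, which is the main theorem of Hamenstädt's preprint [Ha].
- For Kodaira fibrations, the non-isotrivial holomorphic bundles, Liu [Liu] proved that the slope c₁²/c₂ = 2 + 3σ/χ is less than 3. Lin [Lin] recently obtained the uniform bound 3 − 10⁻¹².
- The record examples, due to Catanese and Rollenske [CR], have slope 8/3, that is, σ/χ = 2/9.
- Hamenstädt's bound gives H_g ≥ 3/(g−1). The general upper bounds were 6/(g−2) for even g [BD] and 6/(g−1) for odd g [Mon]. Monden also proved h_g(n) = 2 for n ≠ 0 and g ≥ 39|n|.

**New results.** We determine the optimal constant.

**Theorem A.** *Every Σ_g-bundle X over Σ_h, with g ≥ 2 and h ≥ 1, satisfies*
$$|\sigma(X)|\le \tfrac{5}{18}\,\chi(X).$$
*In particular, every Kodaira fibration satisfies c₁² ≤ (17/6)c₂.*

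Thus signature 4n requires |n| ≤ (5/18)(g−1)(h−1). This condition is asymptotically sufficient, uniformly in h.

**Theorem B.** *For every ε > 0 there is g(ε) with the following property. If g ≥ g(ε), h ≥ 2, and n is an integer with |n| ≤ (5/18 − ε)(g−1)(h−1), then some Σ_g-bundle over Σ_h has signature 4n.*

The two theorems immediately give the following.

**Corollary C.** *For every ε > 0, all sufficiently large g and all n ≠ 0,*
$$\frac{18}{5}\,\frac{|n|}{g-1}\ \le\ h_g(n)-1\ \le\ \Big\lceil\Big(\frac{18}{5}+\varepsilon\Big)\frac{|n|}{g-1}\Big\rceil .$$
*The lower bound holds for all g ≥ 3. In particular, g·H_g → 18/5 as g → ∞.*

The inequality extends to singular fibrations. Our Lefschetz fibrations f: X → Σ_b have essential vanishing cycles and may have several critical points on one fibre. They therefore include all semistable holomorphic fibrations. If f has ν critical points, put K_f² = 3σ(X) + 2ν. For holomorphic f, this is the square of the relative canonical class.

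**Theorem D.** *Let f: X → Σ_b be a Lefschetz fibration of genus g ≥ 2 with s singular fibres, where 2b−2+s > 0. Then*
$$|K_f^2|\le \tfrac56\,(2g-2)(2b-2+s).$$
*For every g ≥ 2, equality holds for some semistable holomorphic fibration of genus g.*

For semistable holomorphic fibrations, the inequality with 1 in place of 5/6 is due to Vojta [Vo]. Tan [Ta] and Liu [Liu] showed that Vojta's inequality is strict.

**Corollary E.** *For g ≥ 2, the Dehn twist along any essential simple closed curve in Σ_g has stable commutator length at least 3/(46g−10).*

The general lower bound was 1/(18g−6), due to Endo–Kotschick and Korkmaz (see [EK] and [Mon, §1.3]).

We do not determine H_g for fixed g, and we do not claim that 17/6 is optimal among Kodaira fibrations.

**Method.** The number 36σ is obtained by evaluating the cyclic-order cocycle on five points of the circle at infinity of the fibre. This was also used by Bucher and Campagnolo [BC]. An ideal triangulation of the fibre gives a primitive of this cocycle, essentially the sign of a shear coordinate. The main new step is an explicit primitive for the difference of two such primitives (Proposition 3.2). It contributes at most 3 + 2 = 5 per ideal triangle.

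The constant 5/6 was suggested by Teichmüller curves of quadratic differentials with simple zeros; compare [EKZ]. None of the earlier signature bounds is used.

## 2. Ideal triangulations

Fix a closed hyperbolic surface F = ℍ²/Γ of genus g. Let S = ∂ℍ², and put **N = 4g−4**.

For Y ⊂ S, let C_*(Y) be the real oriented chain complex of the full simplex on Y. Its cochains are the alternating functions of tuples in Y. A tuple of distinct points is *positive* if it is in counterclockwise cyclic order. Let o and Ω be the alternating cochains of degrees 2 and 4 that equal 1 on positive tuples. Then
$$\operatorname{Alt}(o\cup o)=\tfrac13\,\Omega. \tag{1}$$
Indeed, fix the point shared by the two factors. The three pairings of the remaining four points contribute +1, −1, +1.

Let c be an oriented nonseparating simple closed geodesic. Let P and P⁻ be the sets of forward and backward endpoints of its lifts. They are disjoint, because c is not conjugate to c⁻¹.

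Take an ideal triangulation of the twice-punctured surface F∖c, and spin both ends around c in the direction of c. This standard construction of Thurston gives a maximal geodesic lamination consisting of c and finitely many isolated leaves. Let 𝒜 be the set of complementary ideal triangles in ℍ². We call 𝒜 a *spun triangulation with core c*, and write P_𝒜 and P_𝒜⁻ for P and P⁻. We use the following properties.

- The triangles have disjoint interiors and vertices in P. They form N free Γ-orbits.
- Each side is an isolated leaf and belongs to two triangles. All other leaves are lifts of c.
- Sides accumulate on each lift of c from both sides. All sides sufficiently close to that lift share its forward endpoint.

Summing positively oriented orbit representatives gives a cycle z_𝒜 in the coinvariants C₂(P)_Γ.

Any Γ-equivariant map θ: ℍ² → P, continuous or not, induces a chain map from the singular chains of F to C_*(P)_Γ. To define it, lift a simplex and apply θ to its vertices.

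**Lemma 2.1.** *θ_\*[F] = [z_𝒜].*

*Proof.* Since P ∩ P⁻ = ∅ and Γ is torsion-free, Γ acts freely on the finite subsets of P with at least two elements. So C_{≥1}(P) is a free resolution of I = ker(ℝ[P] → ℝ), and H₂(C_*(P)_Γ) = H₁(Γ; I). As P = Γ/⟨c⟩, there is an exact sequence
$$H_2(\Gamma;\mathbb R)\to H_1(\Gamma;I)\to H_1(\langle c\rangle;\mathbb R)\to H_1(\Gamma;\mathbb R).$$
The last map is injective, so H₁(Γ; I) has dimension at most one. The cocycle o is signed area divided by π. It therefore takes the same nonzero value N on both classes. ∎

**Lemma 2.2.** *Partition S into n ≥ 3 consecutive arcs I₀, …, I_{n−1}, all of the form (x,y] or all of the form [x,y), with endpoints outside P⁻. Regard the arcs as the vertices of a convex n-gon. The triangles of 𝒜 with vertices in three different arcs correspond bijectively to the faces of a triangulation of this n-gon.*

We call this triangulation the *trace* of 𝒜. For n = 3, we call the unique triangle the *median*.

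*Proof.* By symmetry, assume I_i = (p_i, p_{i+1}]. First let n = 3.

Suppose a triangle has one vertex in each arc. The vertices of any other triangle lie in a closed arc between two consecutive vertices of the first, and such an arc misses some I_i. This proves uniqueness.

For existence, we need a triangle (x,y,z) such that each of [x,y), [y,z), [z,x) contains one p_i. Call [x,y) *light* if x and y are the ends of a side and [x,y) contains at most one p_i. Light arcs exist, and their lengths are bounded away from the length of S. So a sequence of light arcs with lengths tending to the supremum subconverges to an arc bounded by a leaf.

This leaf is not a lift of c. If it were, nearby sides would share its forward endpoint, and their other endpoints would approach its backward endpoint from both directions. The backward endpoint is not a p_i, so we would obtain a light arc longer than the supremum.

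The leaf is therefore isolated, and there is a longest light arc [x,y). Let (x,y,z) be the adjacent triangle with z outside this arc. If [y,z) or [z,x) contained two of the p_i, its complement would be a longer light arc. So (x,y,z) is the required triangle.

For general n, uniqueness for n = 3 shows that distinct triangles have distinct images in the n-gon. The sides of the images do not cross, so the images are faces of some triangulation. Given any face of that triangulation, merge the I_i into three arcs separating its vertices. No other face has its vertices separated in this way, so this face is the image of the median. ∎

For a positive tuple (p_i) we always write I_i = (p_i, p_{i+1}], with cyclic indices. For a positive 4-tuple outside P⁻, define
$$\beta_{\mathcal A}(p_0,p_1,p_2,p_3)=\begin{cases}+1&\text{if the trace has diagonal } I_1I_3,\\-1&\text{if the trace has diagonal } I_0I_2.\end{cases}$$
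A cyclic shift changes the sign, so β_𝒜 extends to a Γ-invariant alternating 3-cochain.

**Lemma 2.3.** *δβ_𝒜 = Ω on S∖P⁻.*

*Proof.* Take a positive 5-tuple. Every triangulation of a pentagon is a fan, so after a cyclic shift the trace is the fan at I₄. When any one point is deleted, the remaining diagonal is incident to the last of the four arcs. Hence β_𝒜 = 1 on all five faces, and the alternating sum is 1. ∎

## 3. Comparing two triangulations

Let 𝒜 and ℬ be spun triangulations whose cores are different unoriented geodesics. The four sets P_𝒜, P_𝒜⁻, P_ℬ, P_ℬ⁻ are then pairwise disjoint. We define two kinds of alternating 2-cochains on Y = S∖(P_𝒜⁻ ∪ P_ℬ⁻).

**The median cochain.** For distinct points x, y in a given arc, put ⟨x,y⟩ = 1 if x precedes y, and ⟨x,y⟩ = −1 otherwise. For a positive triple (p₀,p₁,p₂), let a_i, b_i ∈ I_i be the vertices of its medians in 𝒜 and ℬ. Set
$$\mu(p_0,p_1,p_2)=\langle a_0,b_0\rangle+\langle a_1,b_1\rangle+\langle a_2,b_2\rangle .$$

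**The hexagon cochains.** By Lemma 2.2, each A ∈ 𝒜 has a unique *partner* B ∈ ℬ whose vertices alternate with those of A, and conversely. Call H = (A,B) a *hexagon*. The hexagons form N free Γ-orbits.

Label the vertices of H positively as v₀, …, v₅, with those of A having even indices. Put J_j = [v_j, v_{j+1}). Let η be the alternating 2-cochain on ℤ/6 given by
$$\eta(j-1,j,j+1)=\eta(j-2,j,j+2)=(-1)^j$$
and vanishing on all other three-element subsets. Let η_H be its pullback under the map S → ℤ/6 that sends J_j to j.

Up to rotation, ℤ/6 has three four-element subsets. Direct computation gives
$$\delta\eta(j,j+1,j+2,j+3)=2(-1)^j,\qquad \delta\eta(0,1,2,4)=\delta\eta(0,1,3,4)=0. \tag{2}$$
So δη_H is nonzero exactly when its four arguments occupy four consecutive arcs J_j.

**Lemma 3.1.** *For a given triple in Y, only finitely many η_H are nonzero.*

*Proof.* Otherwise there are a hexagon H and distinct γ_k ∈ Γ such that the three points lie in three different arcs of every γ_kH. By the convergence property of Γ, after passing to a subsequence, γ_k converges to a constant ξ on the complement of one point of S. We may also assume that all six vertices of γ_kH converge.

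If all six converge to ξ, choose two of our points different from ξ. They eventually lie in the same arc, a contradiction.

Otherwise exactly one vertex γ_kv has a different limit. Let ℓ be the lift of a core with forward endpoint v. The geodesics γ_kℓ converge to a geodesic. Lifts of the core are locally finite, so this sequence is eventually constant. Its backward endpoint is ξ, and hence ξ ∉ Y. Five vertices converge to ξ, so our three points eventually occupy at most two arcs. This is again a contradiction. ∎

We can therefore define a Γ-invariant cochain
$$\varphi_{\mathcal{AB}}=\mu+\sum_H\eta_H .$$
Exchanging 𝒜 and ℬ changes the sign of every term, so φ_{ℬ𝒜} = −φ_{𝒜ℬ}.

**Proposition 3.2.** *δφ_{𝒜ℬ} = 2(β_𝒜 − β_ℬ) on Y.*

*Proof.* Fix a positive tuple p = (p₀,p₁,p₂,p₃).

By (2), δη_H(p) ≠ 0 exactly when some I_j contains three vertices x₁, x₂, x₃ of H, in this order, and the remaining vertices satisfy x₄ ∈ I_{j+1}, x₅ ∈ I_{j+2}, x₆ ∈ I_{j+3}. In this case call H *special at j*. One triangle of H then has a side joining I_{j−1} to I_{j+1}, and the other has a side joining I_j to I_{j+2}. Neither side can cross the diagonal of the trace of its own family. So special hexagons occur only if β_𝒜(p) ≠ β_ℬ(p).

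*Case 1: β_𝒜(p) = β_ℬ(p).* After a cyclic shift, both traces have diagonal I₁I₃. Deleting p₀ and deleting p₁ give the same two medians and the same three comparisons. These two terms cancel in δμ(p), and so do the terms for p₂ and p₃. There are no special hexagons, so δφ_{𝒜ℬ}(p) = 0.

*Case 2: β_𝒜(p) ≠ β_ℬ(p).* After a cyclic shift, β_𝒜(p) = 1 and β_ℬ(p) = −1. For each j ∈ ℤ/4, the traces provide a triangle D_j with vertices
$$d_j^-\in I_{j-1},\qquad d_j\in I_j,\qquad d_j^+\in I_{j+1}.$$
It belongs to 𝒜 for even j and to ℬ for odd j. Since D_{j−1} and D_{j+1} do not cross, d_{j−1}^+ ≤ d_{j+1}^- in I_j.

Deleting p_{j−1} merges I_{j+2} with I_{j+3}, and the two medians are then D_j and D_{j+1}. Including its sign, this face contributes
$$\langle d_{j+1}^-,d_j\rangle+\langle d_{j+1},d_j^+\rangle+1$$
to δμ(p). Summing and reindexing gives
$$\delta\mu(p)=4+\sum_j\big(\langle d_{j+1}^-,d_j\rangle+\langle d_j,d_{j-1}^+\rangle\big)=4-2k,$$
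where k is the number of indices j such that
$$d_{j-1}^+<d_j<d_{j+1}^- . \tag{3}$$

We claim that there is exactly one hexagon special at j if (3) holds, and none otherwise.

Suppose H is special at j. Then (x₂,x₄,x₆) is D_j, which determines H. The triangle (x₁,x₃,x₅) belongs to the same family as D_{j−1} and D_{j+1}, so it crosses neither. This gives
$$d_{j-1}^+\le x_1<d_j<x_3\le d_{j+1}^-,$$
and (3) holds.

Conversely, assume (3), and let D′ be the partner of D_j. Consider the closed arc [d_{j+1}^-, d_{j+1}^+], which is bounded by a side of D_{j+1}. The triangle D′ has a vertex in (d_j^-, d_j), hence outside this arc. Since D′ does not cross that side, it has no vertex in the interior of the arc. In particular it has no vertex in I_{j+1}. Symmetrically, it has none in I_{j−1}. Its vertices alternate with those of D_j, so two lie in I_j and one lies in I_{j+2}. Thus D_j and D′ form a hexagon special at j, proving the claim.

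Finally, let H be special at j. The label of x₂ = d_j as a vertex of H has the parity of j. The point p_{j+1} lies in the arc of H that starts at x₃. By (2),
$$\delta\eta_H(p_{j+1},p_{j+2},p_{j+3},p_j)=2(-1)^{j+1}.$$
The cyclic shift from p to this tuple also has sign (−1)^{j+1}, so δη_H(p) = 2. Altogether, δφ_{𝒜ℬ}(p) = (4−2k) + 2k = 4. ∎

**Proposition 3.3.** *Let 𝒞 be a spun triangulation whose core differs from those of 𝒜 and ℬ. Then*
$$|\varphi_{\mathcal{AB}}(z_{\mathcal C})|\le5N,\qquad \varphi_{\mathcal{AB}}(z_{\mathcal A})=-5N,\qquad \varphi_{\mathcal{AB}}(z_{\mathcal B})=5N.$$

*Proof.* Allow also 𝒞 = 𝒜. Counting Γ-orbits of pairs (H,C) in two ways gives
$$\varphi_{\mathcal{AB}}(z_{\mathcal C})=\sum_{C\in\mathcal C/\Gamma}\mu(C)+\sum_{H\bmod\Gamma}\ \sum_{C\in\mathcal C}\eta_H(C).$$
Both outer sums have N terms, and |μ(C)| ≤ 3.

Apply Lemma 2.2 to 𝒞 and the arcs J_j. The inner sum is the sum of η over the faces of a triangulated hexagon. If the triangulation has a central face (j, j+2, j+4), it has three ears, and the sum is (−1)^j(1−3). Otherwise it has two ears, and η vanishes on its other two faces. In both cases the inner sum has absolute value at most 2. This proves the inequality.

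Now let 𝒞 = 𝒜. Each A ∈ 𝒜 is its own median, and its vertices are the last points of the arcs I_i. So μ(A) = −3. For H = (A,B), the triangle A gives the central face (0,2,4), so the inner sum is −2. Hence φ_{𝒜ℬ}(z_𝒜) = −5N. The last equality follows by antisymmetry. ∎

## 4. Proof of Theorem A

Let f: X → Σ = Σ_h be a bundle with fibre F, and let G = π₁(X). The conjugation action of G on Γ induces an orientation-preserving action of G on S that extends the action of Γ. It carries spun triangulations to spun triangulations.

By a theorem of Morita [Mor], the Euler class of this action is the Euler class e of the vertical tangent bundle. The real Euler class of a circle action is represented, up to sign, by o/2. Thus, for any G-equivariant map θ from the universal cover X̃ to S, the cocycle θ\*o represents ±2e. The signature theorem gives 3σ(X) = ⟨e², [X]⟩. By (1),
$$36\,\sigma(X)=\langle\theta^*\Omega,[X]\rangle. \tag{4}$$

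**Triangulations.** Decompose Σ into 4h+2 triangles, using three vertices in total, so that each triangle has three distinct vertices. For example, pull back the two hemispheres under the cyclic cover y^{2h+1} = x(x−1) of the sphere.

Choose a spun triangulation of the fibre over each vertex. There are finitely many edges, so we can arrange that along each edge the cores at its two ends are non-isotopic. We obtain an equivariant family 𝒜_v, indexed by the vertices v of the universal cover Σ̃, in which adjacent vertices have different cores. Write P_v, z_v, β_v and φ_{vv′} for the associated objects.

The group G acts freely on X̃. We can therefore choose θ so that, for every closed cell of Σ̃, the points over that cell map into the union of the sets P_v at its vertices.

**Chains.** Choose fundamental singular chains for the preimages in X of the vertices, edges and triangles of Σ, successively and with compatible boundaries. The chains over the triangles sum to a fundamental cycle of X.

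Lift these chains to X̃/Γ and apply θ. This gives equivariant families of chains z′_v, w′_{vv′} and u_t in C_*(S)_Γ, of degrees 2, 3 and 4. Each involves only the sets P_v at the vertices of its cell.

By Lemma 2.1, we can equivariantly choose y_v ∈ C₃(P_v)_Γ with ∂y_v = z_v − z′_v. Put w_{vv′} = w′_{vv′} + y_{v′} − y_v. For a positively oriented triangle t with vertices 0, 1, 2 we then have
$$w_{ji}=-w_{ij},\qquad \partial w_{ij}=z_j-z_i,\qquad \partial u_t=w_{01}+w_{12}+w_{20}.$$
All points occurring here lie in P₀ ∪ P₁ ∪ P₂, which is disjoint from P₀⁻ ∪ P₁⁻ ∪ P₂⁻. So all the cochains below are defined on these chains.

**The estimate.** Put m_{ij} = ½(β_i + β_j)(w_{ij}). This number depends only on the oriented edge of Σ, and m_{ji} = −m_{ij}. By Propositions 3.2 and 3.3,
$$(\beta_i-\beta_j)(w_{ij})=\tfrac12\varphi_{ij}(z_j-z_i)=5N.$$
Hence β_i(w_{ij}) = m_{ij} + 5N/2 and β_j(w_{ij}) = m_{ij} − 5N/2. The same propositions give
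$$\beta_0(w_{12})=\beta_1(w_{12})+\tfrac12\varphi_{01}(z_2-z_1)=m_{12}+\tfrac12\varphi_{01}(z_2).$$
By Lemma 2.3,
$$\Omega(u_t)=\beta_0(w_{01}+w_{12}+w_{20})=m_{01}+m_{12}+m_{20}+\tfrac12\varphi_{01}(z_2).$$

Sum over the triangles of Σ. The edge terms cancel, so (4) and Proposition 3.3 give
$$36\,|\sigma(X)|\le \tfrac{5N}{2}(4h+2)=10(g-1)(4h+2).$$

Apply this to the pullback of X under a connected k-fold covering of Σ. We get
$$36k\,|\sigma(X)|\le10(g-1)\big(4k(h-1)+6\big).$$
Letting k → ∞ yields 36|σ(X)| ≤ 40(g−1)(h−1) = 10χ(X). The statement on Kodaira fibrations follows from c₁² = 2χ + 3σ and c₂ = χ. ∎

## 5. Removing singular fibres

We now approximate any Lefschetz fibration by surface bundles.

Let f: X → Σ_b be as in Theorem D, with s > 0. Removing neighbourhoods of the singular fibres leaves a bundle E → Σ° over a surface with boundary, and
$$\chi(E)=(2g-2)(2b-2+s)>0.$$
Each boundary monodromy has a *standard* representative. This is the identity outside finitely many disjoint essential annuli, and on each annulus it is a shear performing a positive integral number of Dehn twists.

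Call such an E a *twist bundle*, and call the removed neighbourhoods its *fillings*. Write ν(E) for the total number of twists, and put κ(E) = K_f².

**Lemma 5.1.** *Let E′ → E be a fibre-preserving covering of twist bundles, of degree D. Suppose that the standard boundary monodromies of E′ are lifts of powers of those of E. Then κ(E′) = Dκ(E).*

*Proof.* Let ω be the relative canonical line bundle of X for an almost complex structure compatible with f. Away from the critical points, ω is the vertical cotangent bundle. We have c₁(X)² = 2χ(X) + 3σ(X) and χ(X) = (2g−2)(2b−2) + ν. It follows that κ(E) = c₁(ω)².

Over each boundary mapping torus, choose a connection on ω with two properties. Outside the annuli, it is pulled back from the fibre. Over slightly larger annuli, the trivialisation given by the circle direction is parallel.

This connection extends over the filling so that the square of its curvature vanishes. Outside the annuli the filling is a product with a disc, and we use the product connection. An annulus with k twists is filled by the minimal resolution of the local model xy = t^k. There dx/x trivialises ω and extends the given trivialisation up to homotopy, so we use a flat connection.

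Consequently κ(E) is the integral over E of the square of the Chern form, for any connection with this boundary behaviour. Such a connection pulls back to one of the same kind on E′. ∎

We use the following observation repeatedly. Any lift of a standard multitwist to a finite cover has a standard power. Indeed, outside the preimages of the annuli the lift is a deck transformation, and so has finite order there.

The next estimate is due to Kotschick [Ko2]; see also [Mon].

**Lemma 5.2.** *There is an absolute constant C with the following property. In the mapping class group of genus g ≥ 3, with or without a marked point, a product of ν commuting nonseparating Dehn twists has stable commutator length at most Cν/g.*

*Proof.* The mapping class group of genus 3 with one boundary component is perfect. So a nonseparating twist there is a product of some number C₀ of commutators.

Use ⌊g/3⌋ disjoint copies of this surface. Commutators with disjoint supports combine into one. Hence a product of ⌊g/3⌋ commuting conjugate twists is a product of C₀ commutators. Homogeneous quasimorphisms are conjugation invariant and additive on commuting elements, so the claim follows from Bavard duality [Ba]. ∎

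**Proposition 5.3.** *For every twist bundle E there is a sequence of closed surface bundles Y, with base genus at least 2 and fibre genus tending to infinity, such that*
$$\frac{3\sigma(Y)}{\chi(Y)}\longrightarrow\frac{\kappa(E)}{\chi(E)}.$$
*If the Lefschetz fibration X has a section, the bundles Y can be chosen to have sections.*

*Proof.* We first pass to covers in which the number of twists is negligible. We then cap off the boundary with commutators, as in [EKKOS].

After a covering of the base, assume that Σ° has s ≥ 2 boundary components. Since π₁(Σ°) is free, the monodromy lifts to the mapping class group with a marked point, which acts on Γ. If X has a section, use the lift that it defines. The boundary monodromies are then standard with the marked point outside the annuli.

*Covering the fibre.* Fix r ≥ 2. Let F₁ → F be the covering with deck group H₁(F; ℤ/r), and let F′ → F₁ be the covering with deck group H₁(F₁; ℤ/r). Let d be the degree of F′ → F, and let g′ be the genus of F′.

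Every component of the preimage in F₁ of an essential simple closed curve is nonseparating. For a nonseparating curve this follows from homology. For a separating curve, the dual graph of the preimage is complete bipartite with at least two vertices on each side, so it has no separating edge. It follows that every component of the preimage in F′ is nonseparating and covers the original curve with degree at least r.

The subgroup π₁(F′) is characteristic in Γ. So F′ → F extends to a fibrewise covering E′ → E, and the marked section lifts.

*Covering the base.* Choose a homomorphism π₁(Σ°) → ℤ with values 1, …, 1, 1−s on the boundary loops. Let E_m be the pullback of E′ to the associated cyclic m-fold cover of Σ°. This cover has at most 2s−2 boundary components.

For sufficiently divisible m, the bundle E_m is a twist bundle satisfying the hypothesis of Lemma 5.1. Thus
$$\chi(E_m)=md\,\chi(E),\qquad \kappa(E_m)=md\,\kappa(E),\qquad \nu(E_m)\le \frac{md\,\nu(E)}{r^2}. \tag{5}$$
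For the last inequality, note that an annulus has at most d/r preimages, and the amount of twisting on each is divided by at least r.

*Capping off.* Keep r fixed and let m → ∞. Up to conjugacy, the boundary monodromies of E_m are large powers of finitely many fixed multitwists. By Lemma 5.2, they can be written using a total of at most Cν(E_m)/g′ + o(m) commutators.

An expression by q commutators defines a bundle over a genus-q surface with one boundary component. Glue these *caps* to E_m to obtain a closed surface bundle Y. If X has a section, choose the commutators in the group with a marked point. Then Y has a section.

A cap over genus q has |χ| ≤ (2g′−2)(2q+1) and |σ| ≤ b₂ ≤ 4g′q + 1. A filling with k critical points has |σ| ≤ b₂ ≤ k + 1. Novikov additivity now gives
$$\chi(Y)=\chi(E_m)+O(\nu(E_m))+o(m),$$
$$3\sigma(Y)=\kappa(E_m)+O(\nu(E_m))+o(m),$$
with absolute constants in the O-terms. Divide by md and use (5). Letting first m and then r tend to infinity proves the proposition. ∎

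The inequality in Theorem D follows. For s = 0 it is Theorem A. For s > 0, apply Theorem A to the bundles of Proposition 5.3.

*Proof of Corollary E.* Suppose that t_c^n, with n > 0, is a product of q commutators. This gives a twist bundle E with ν(E) = n, over a genus-q surface with one boundary component.

We have σ(E) ≤ b₂(E) ≤ 4gq + 1. The filling has signature 1−n if c is nonseparating, and −n if c is separating. By the inequality in Theorem D,
$$-\tfrac{10}{3}(g-1)q\ \le\ \kappa(E)\ \le\ 3(4gq+1)+3(1-n)+2n.$$
Hence n ≤ (46g−10)q/3 + 6. Let n → ∞. ∎

## 6. The extremal fibrations

We now prove the equality statement in Theorem D. Consider the genus-2 family over the u-line given by
$$y^2=u\,(x^3-u^3)(u^3x^3-1).$$
It is a double cover of ℙ¹ × ℙ¹. The branch curve has bidegree (6,8) in (x,u). It consists of the fibres u = 0 and u = ∞, together with the six curves x = ζu and xu = ζ, where ζ³ = 1. Its singularities are:

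- three nodes on each of the six fibres with u⁶ = 1;
- four ordinary quadruple points, where x and u both lie in {0, ∞}.

Take the canonical resolution. Over each u with u⁶ = 1, the fibre consists of two rational curves joined by three (−2)-curves. Over u = 0 and u = ∞, it consists of two elliptic curves joined by a (−1)-curve of multiplicity 2. Contracting these two (−1)-curves gives a semistable fibration f with b = 0 and s = 8. The curve x = u gives a section.

The relative canonical class of ℙ¹ × ℙ¹ plus half the branch class is (−2,0) + (3,4) = (1,4), which has square 8. Each quadruple point lowers K_f² by 2, the nodes do not change it, and each contraction raises it by 1. Therefore
$$K_f^2=2\cdot8-4\cdot2+2=10=\tfrac56\cdot2\cdot6 .$$
This is equality for g = 2.

For general g, choose a subgroup of index g−1 in the fundamental group of the fibre. The section lifts the monodromy to automorphisms of that fundamental group. After a finite unramified covering of the punctured base, the monodromy preserves the subgroup. We obtain a holomorphic family of unramified covers of genus g.

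After a further finite unramified covering of the punctured base, the boundary monodromies are nontrivial standard multitwists. They act unipotently on homology, so the family has a semistable completion, which is singular over every puncture. By Lemma 5.1, the ratio κ/χ is still 5/6. This completes the proof of Theorem D. ∎

## 7. Proof of Theorem B

Let Mod_g¹ be the mapping class group of genus g with one boundary component ∂. Call (g,h,σ) *realised* if some homomorphism π₁(Σ_h) → Mod_g¹ gives a bundle of signature σ after ∂ is capped with a disc. We use three known results.

- **[Me]** Up to a universal sign, the signature of a bundle is the signature of the cup product form on H¹(Σ_h; H¹(Σ_g; ℝ)). It vanishes when g = 2.
- **[BKM]** A section of a surface bundle over Σ_h, with g, h ≥ 1, has self-intersection of absolute value at most 2h−2. On any compact surface of genus at least 2 with boundary, the k-th power of a boundary twist is a product of h commutators whenever |k| ≤ 2h−2.
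- **[Mon]** The triple (39,2,4) is realised.

We need four operations.

**(i)** *If (g,h,σ) and (g′,h,σ′) are realised, so is (g+g′, h, σ+σ′). Also, (g,h,0) is always realised.*

Let the two monodromies act on disjoint subsurfaces. The representation on homology is then the direct sum. For the second statement, use the trivial monodromy.

**(ii)** *If (g,2,σ) is realised, h ≥ 2 and |j| ≤ h−1, then (g,h,jσ) is realised.*

Pull back under a map Σ_h → Σ₂ of degree j.

**(iii)** *If a Σ_g-bundle over Σ_h has signature σ and a section, then (g+2,h,σ) is realised.*

The section gives a relation ∏[a_i,b_i] = t_∂^k in Mod_g¹, with |k| ≤ 2h−2. Attach along ∂ a genus-2 surface with two boundary components. On it, write t_∂^{−k} = ∏[a′_i,b′_i] using h commutators. Then ∏[a_ia′_i, b_ib′_i] = 1 in Mod_{g+2}¹. The new summand of the homology representation comes from a genus-2 bundle, so it contributes no signature.

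**(iv)** *If (g,h,σ) is realised and h ≥ 2, then ((h−1)g, 2, σ) is realised.*

This is a general form of the rotation argument in [Mon]. Put m = h−1. Regard π₁(Σ_h) as the preimage of mℤ under a surjection π₁(Σ₂) → ℤ. Inducing the given monodromy gives a homomorphism
$$\pi_1(\Sigma_2)\to(\mathrm{Mod}_g^1)^m\rtimes\mathbb Z,$$
where ℤ permutes the factors cyclically.

The target maps to Mod_{mg}¹. To see this, attach m copies of the fibre to a disc with m symmetrically placed holes. Send the generator of ℤ to the rotation by 2π/m, tapered to the identity near the outer boundary.

The resulting homology representation of π₁(Σ₂) is the induced representation. Shapiro's isomorphism preserves the cup product form, so the signature is unchanged.

**Conclusion.** We may assume ε < 5/18. Apply Proposition 5.3 to the genus-2 fibration of Section 6. It gives bundles with sections, with fibre genus tending to infinity, and with σ/χ → 5/18. By (iii) and (iv), there is a realised triple (g₀, 2, 4n₀) with
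$$n_0/g_0>\tfrac5{18}-\tfrac\varepsilon2 .$$

Put k = ⌊(g − 39n₀)/g₀⌋. For all g above a threshold depending only on ε, we have kn₀ ≥ (5/18 − ε)g.

Now let h ≥ 2 and 0 ≤ n ≤ (5/18 − ε)(g−1)(h−1). Write n = qn₀ + r with 0 ≤ r < n₀. Then q ≤ k(h−1), so q = j₁ + ⋯ + j_k with 0 ≤ j_i ≤ h−1.

By (ii), the triples (g₀, h, 4j_in₀) and (39,h,4) are realised. Use (i) to add the former for i = 1, …, k, together with r copies of the latter. The result has signature 4n and fibre genus kg₀ + 39r ≤ g. Adding a trivial summand raises the genus to g. Reversing the orientation of the base handles negative n. ∎
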